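# Percolation at p = 1/2 detects the conformal type of a planar triangulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that site percolation at $p=1/2$ on a bounded-degree plane triangulation has an infinite cluster if and only if the triangulation is transient. This proves a conjecture of Benjamini and answers his converse question. In the transient case every hyperbolic half-plane contains infinitely many infinite clusters of each colour. In the nonamenable case $p_c<1/2$. Every recurrent planar graph, with no bound on the degrees, fails to percolate at $1/2$. The main estimates bound connection probabilities in an arbitrary finite planar graph in terms of effective resistance, with absolute constants. They also give Russo–Seymour–Welsh bounds without any symmetry.

## 1. Introduction

Timár [T] showed that half-plane coexistence of infinite clusters distinguishes hyperbolic from parabolic unimodular planar maps, adding to the dichotomy of Angel, Hutchcroft, Nachmias and Ray [AHNR]. These results depend on the mass transport principle. Benjamini [B] conjectured that percolation at $1/2$ sees the conformal type of a *single* triangulation, with no invariance at all. We prove this.

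Graphs are locally finite and, unless stated otherwise, simple. A *plane triangulation* is the 1-skeleton of a simplicial complex homeomorphic to the plane. Under $\mathbb P_p$ each vertex is independently black with probability $p$ and white otherwise, and $\mathbb P=\mathbb P_{1/2}$. A *cluster* is a connected component of one colour. The threshold for an infinite black cluster is $p_c$.

**Theorem 1.**

(a) A connected recurrent planar graph has no infinite cluster, $\mathbb P$-almost surely.

(b) A plane triangulation whose dual graph is transient has infinite clusters of both colours, $\mathbb P$-almost surely.

In particular, a bounded-degree plane triangulation percolates at $p=1/2$ if and only if it is transient.

The degree bound in the last sentence cannot be dropped. Repeatedly inserting vertices inside faces can make any triangulation transient, and it does not change which of the original vertices are connected.

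For a finite graph put $\mathcal E(h)=\sum_{uv\in E}(h(u)-h(v))^2$. For a vertex $x$ and a set $Y\not\ni x$, the effective conductance and resistance are
$$\mathcal C(x,Y)=\min\{\mathcal E(h):h(x)=0,\ h|_Y=1\},\qquad \mathcal R(x,Y)=1/\mathcal C(x,Y).$$
Write $x\leadsto Y$ if some path from $x$ to $Y$ has all its interior vertices black.

**Theorem 2.** There are absolute constants $c,C>0$ such that, in every finite planar graph:

(a) $\mathbb P(x\leadsto Y)\le 2\exp(-c\,\mathcal R(x,Y))$ for every $x$ and $Y\not\ni x$;

(b) $\mathbb P(x\not\leadsto y)\ge \exp(-C\,\mathcal C(x,y))$ for all distinct nonadjacent $x,y$.

By He and Schramm [HS], a transient bounded-degree plane triangulation has a circle packing whose carrier is the unit disc $\mathbb D$. We view $\mathbb D$ as the hyperbolic plane.

**Theorem 3.** Let $T$ be a bounded-degree plane triangulation.

(a) If $T$ is transient and packed in $\mathbb D$, then $\mathbb P$-almost surely every hyperbolic half-plane contains infinitely many infinite clusters of each colour.

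(b) If $T$ is nonamenable, then $p_c(T)<1/2$.

**Corollary 4.** There is an absolute constant $C$ such that the following hold at $p=1/2$.

(a) Take a straight-line triangulation of $\mathbb R^2$ with edges of length at most 1 and at most $Q$ edges meeting any unit square. Give each cell of the barycentric dual the colour of its vertex. For $n\ge10$ and $\rho\ge1$, every $\rho n\times n$ rectangle has a black crossing in the long direction with probability at least $e^{-CQ\rho}$.

(b) Tile the unit square by finitely many squares, at most three meeting at any point, and colour the squares. A black left–right crossing has probability at least $e^{-C(1+\bar\Delta)}$, where $\bar\Delta=\sum_s\deg(s)\operatorname{area}(s)$ and $\deg(s)$ counts the neighbours of the square $s$.

### Previous results

**The dichotomy.** The best general result was Peled's [P]. He found a small universal $p_0>0$ such that recurrent plane triangulations do not percolate at $p_0$, while transient bounded-degree ones percolate at $1-p_0$. Theorem 1 reaches the optimal value $1/2$ in both directions.

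Glazman, Harel and Zelesko [GHZ] proved that for $p\le1/2$ a planar graph has zero or infinitely many infinite black clusters. They deduced that there are none on unimodular, invariantly amenable planar graphs. Georgakopoulos and Panagiotis [GP] obtained upper bounds on the threshold for bond percolation on triangulations.

**Nonamenable triangulations.** Theorem 3(b) was conjectured by Benjamini and Schramm [BS1]; see also [B]. It was known under transitivity [BS2], and for minimum degree at least 7, by Haslegrave and Panagiotis [HP].

**Crossing estimates.** The general Russo–Seymour–Welsh theorem of Köhler-Schindler and Tassion [KT] assumes the symmetries of $\mathbb Z^2$. Bollobás and Riordan [BR] proved criticality of periodic self-dual models using a weaker crossing estimate. To my knowledge, Corollary 4(a) is new even for doubly periodic triangulations without further symmetry.

Corollary 4(b) proves Benjamini's square tiling conjecture [B] for finite tilings with bounded $\bar\Delta$. The full conjecture asks for a bound independent of $\bar\Delta$, and I do not prove that.

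### Method

The starting point is an exact $L^2$ identity for sums along interfaces (Lemma 5). It comes from Smirnov's colour switching [S], in the loop form of Khristoforov and Smirnov [KS], applied between two faces. Feng [F] has recently outlined an approach to Cardy's formula for the high-temperature Ising model that also combines colour switching with orthogonality and energy identities. I therefore claim no priority for the identity itself.

Here we test the identity against electrical flows on an arbitrary planar graph. Section 5 also uses the arc-splitting idea of [GHZ]. We use Harris's inequality and standard facts about electrical networks [LP].

## 2. An orthogonality identity

A *sphere triangulation* is a finite connected multigraph without self-loops, embedded in the sphere so that every face is bounded by three edges. Let $D$ be its dual, which is cubic. A *dart* is a half-edge of $D$. Label the darts at a vertex $f$ of $D$ counterclockwise by $(f,j)$, $j\in\mathbb Z/3$.

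Let $\omega$ be the set of edges of $D$ that cross edges with differently coloured endpoints. The map from colourings to even subgraphs of $D$ is onto and two-to-one. So $\omega$ is a uniform even subgraph. It consists of disjoint cycles, called *loops*.

For a cycle $\ell$ of $D$, let $D_\ell$ be $D$ with the edges of $\ell$ deleted. The vertices of $\ell$ have degree one in $D_\ell$. If $\ell$ is a loop, the remaining dart at a vertex of $\ell$ is called a *spoke*. A *bundle* is the set of spokes of one loop $\ell$ that lie in one component $K$ of $D_\ell$. Every spoke belongs to exactly one bundle.

We need two properties of a bundle $B$, with loop $\ell$ and component $K$.

**(B1)** *All endpoints of the edges crossed by $B$ have the same colour.* Indeed, $K$ lies on one side of $\ell$. The endpoints in question are among the vertices bordering $\ell$ on that side, and those vertices have one colour.

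**(B2)** *If a function $\theta$ takes opposite values on the two darts of each edge, then*
$$\sum_{a\in B}\theta(a)=-\sum_{f\in V(K)\setminus V(\ell)}\ \sum_j\theta(f,j).$$
This holds because $\theta$ sums to zero over all darts of $K$.

**Lemma 5.** Let $\tau=e^{2\pi i/3}$. For any complex numbers $c_f$,
$$\mathbb E\sum_{B}\Big|\sum_{(f,j)\in B}c_f\tau^j\Big|^2=\frac34\sum_f|c_f|^2, \tag{1}$$
where $B$ ranges over all bundles. Consequently, if $g$ is a real function on darts with $\sum_j g(f,j)=0$ for every $f$, then
$$\mathbb E\sum_B\Big(\sum_{a\in B}g(a)\Big)^2\le\frac12\sum_a g(a)^2. \tag{2}$$

*Proof.* Each dart is a spoke with probability $1/4$, and each vertex has at most one spoke. So the terms of the expanded square that involve a single vertex give the right side of (1). We show that the other terms cancel.

Fix $f\ne f'$, and let $q(j,k)$ be the probability that $(f,j)$ and $(f',k)$ lie in a common bundle. Let $\Theta(j,k)$ be the set of edge sets of $D$ such that:

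- $f$ and $f'$ have degree 3, and all other vertices have degree 0 or 2;
- the component of $f$ consists of three paths from $f$ to $f'$;
- the path starting with $(f,j)$ ends with $(f',k)$.

If $Z$ is the number of even subgraphs of $D$, we claim that
$$q(j,k)=|\Theta(j,k)|/Z. \tag{3}$$

Fix a cycle $\ell$ through $f$ and $f'$ that uses neither $(f,j)$ nor $(f',k)$. Configurations $\omega$ having $\ell$ as a loop correspond to even subgraphs of $D_\ell$. Elements of $\Theta(j,k)$ whose other two paths form $\ell$ correspond to subgraphs of $D_\ell$ whose odd-degree vertices are exactly $f$ and $f'$.

If $f$ and $f'$ lie in different components of $D_\ell$, the second family is empty. If they lie in the same component, symmetric difference with a fixed path from $f$ to $f'$ is a bijection between the two families. Summing over $\ell$ proves (3).

Three internally disjoint paths from $f$ to $f'$ in the sphere have opposite cyclic orders at their two ends. Hence $\Theta(j,k)=\Theta(j+1,k-1)$. By (3), the sum $\sum_{j,k}q(j,k)\tau^{j-k}$ equals $\tau^2$ times itself, so it vanishes. This sum is the coefficient of $c_f\overline{c_{f'}}$ in (1).

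For (2), write $g(f,j)=\operatorname{Re}(c_f\tau^j)$. Then $\sum_jg(f,j)^2=\frac32|c_f|^2$, and (2) follows from (1). ∎

## 3. Proof of Theorem 1(b)

Let $\theta$ be a unit flow of finite energy from a face $f_0$ to infinity in the dual of the triangulation $T$. View it as a function on darts.

Take the subgraph of $T$ induced by a ball of radius $n$ about a vertex of $f_0$. In each of its faces that is not a face of $T$, add a vertex joined to all corners, and colour the new vertices independently. This gives a sphere triangulation $T_n$. Set $g=\theta$ at faces of $T_n$ that are faces of $T$ other than $f_0$, and $g=0$ elsewhere.

Let $\ell$ be a finite loop of the colouring of $T$ with $f_0$ strictly inside it. For large $n$, all faces on or inside $\ell$ are faces of $T_n$. By (B2), the bundle of $\ell$ whose component contains $f_0$ then has $g$-sum $-1$. By (2) and Fatou's lemma,
$$\mathbb E\,\#\{\text{loops surrounding }f_0\}\le\frac12\sum_a\theta(a)^2<\infty.$$

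If all clusters are finite, infinitely many loops surround $f_0$. Indeed, the outer boundary of a finite cluster is a loop, and the vertices bordering it on the outside belong to another finite cluster, so one can iterate.

Thus there is almost surely an infinite cluster. By colour symmetry and Kolmogorov's zero–one law, there is one of each colour. ∎

A bounded-degree plane triangulation is roughly isometric to its dual, so one is transient exactly when the other is [LP, Chapter 2]. The last sentence of Theorem 1 therefore follows from (a) and (b).

## 4. Two vertices on a common face

We first show that a face can be triangulated at a bounded cost in energy.

**Lemma 6.** Let $v_1,\dots,v_m$, $m\ge3$, be the boundary walk of a face of a connected plane graph. Let $h$ be rational-valued, and put $S=\sum_i(h(v_{i+1})-h(v_i))^2$. One can triangulate the face, adding vertices but no self-loops, and extend $h$ so that the new edges have total energy at most $6S$.

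*Proof.* If $S=0$, add one central vertex. Otherwise multiply $h$ by a large integer, so that it is integer-valued and $S\ge m$. Call $|h(u)-h(v)|$ the *step* of an edge $uv$.

First insert a cycle of new vertices $w_i$ with $h(w_i)=h(v_i)$, and join $w_i$ to $v_i$ and $v_{i+1}$. This costs $2S$ and leaves an inner polygon with distinct vertices.

Next, whenever a side of the inner polygon has step $d\ge2$, attach to it a triangle whose two new sides have steps $\lfloor d/2\rfloor$ and $\lceil d/2\rceil$. Their squares sum to at most $5d^2/9$. Repeating until all steps are at most 1 costs at most $S\sum_{k\ge1}(5/9)^k=5S/4$. The inner polygon now has at most $m+S\le2S$ sides.

Finally, choose a vertex of the polygon where $h$ is maximal, and cut it off by joining its two neighbours. The new side again has step at most 1. Repeating until a triangle remains costs at most $2S$. ∎

**Proposition 7.** If $x,y$ are nonadjacent vertices on a common face of a finite plane graph $G$, then
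$$\mathbb P(x\leadsto y)\le A\,\mathcal C(x,y),\qquad A=312.$$

*Proof.* We may assume $G$ is connected. Let $h$ be the minimiser defining $\mathcal C=\mathcal C(x,y)$. It is rational-valued.

Add an edge $e=xy$ in the common face, splitting that face in two. Put vertices $s_1,s_2$ in the two new faces, each joined to all corners of its face. Fill all other faces by Lemma 6. In the resulting sphere triangulation, the edges other than $e$ and those at $s_1,s_2$ have total energy at most $13\mathcal C$.

Set $h(s_1)=h(s_2)=0$. If a dart $a$ at a face $f$ crosses the edge $uv$, oriented counterclockwise around $f$, put $\theta(a)=h(v)-h(u)$. By (B2), $\theta$ sums to zero on every bundle.

Let $f_i$ be the face containing $e$ and $s_i$, and let $a_i$ be its dart crossing $e$. Define $g$ as follows.

- At faces containing neither $s_1$ nor $s_2$, put $g=\theta$.
- At $f_1$ and $f_2$, put $g=0$.
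- At any other face containing $s_i$, let $a$ be the dart crossing the side opposite $s_i$. Put $g(a)=\theta(a)$, and give the other two darts the value $-\theta(a)/2$.

Then $g$ sums to zero at each face, and $\sum_ag(a)^2\le\frac32\cdot2\cdot13\,\mathcal C=39\,\mathcal C$.

Consider the event that $x\leadsto y$ in $G$, that $x,y$ are black, and that $s_1,s_2$ are white. Its probability is $\mathbb P(x\leadsto y)/16$. On this event $a_1$ is a spoke. Let $B$ be its bundle.

A black cycle through $e$ separates $f_1$ from $f_2$, and no loop crosses this cycle. So $a_2\notin B$. By (B1), every dart of $B$ crosses an edge with black endpoints, so $g=\theta$ on $B\setminus\{a_1\}$. Therefore
$$\sum_{a\in B}g(a)=-\theta(a_1)=\pm1.$$
Now (2) gives $\mathbb P(x\leadsto y)/16\le39\,\mathcal C/2$. ∎

## 5. Two arbitrary vertices

In this section $x,y$ are nonadjacent vertices of a finite plane graph $G$, and $\mathcal C=\mathcal C(x,y)$. A *link* is a connected set of vertices of $G-\{x,y\}$ that is adjacent to both $x$ and $y$. Let $N$ be the number of black clusters of $G-\{x,y\}$ that are links.

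**Lemma 8.** $\mathbb EN\le3+14A\,\mathcal C$.

*Proof.* Let $h$ be the minimiser defining $\mathcal C$. For every link $K$, fix a simple path $\gamma_K$ from $x$ to $y$ with interior in $K$.

For an ordered pair of disjoint links $K,K'$, the cycle $\gamma_K\cup\gamma_{K'}$ bounds two open discs. Take the one that lies counterclockwise from $\gamma_K$ to $\gamma_{K'}$ at $x$. Let $G(K,K')$ be the subgraph induced by $x$, $y$ and the vertices of this disc outside $K\cup K'$. In this subgraph $x$ and $y$ lie on a common face, since it avoids the interior of $\gamma_K$.

Call the pair $(K,K')$:

- *thin* if the energy of $h$ on $G(K,K')$ is at most $1/(5A)$;
- *present* if $K$ and $K'$ are both black clusters of $G-\{x,y\}$;
- *bridged* if $x\leadsto y$ in $G(K,K')$.

Thinness is a deterministic property of the pair. Conditioning on presence forces some vertices of $G(K,K')$ to be white and leaves the others independent and fair. By Proposition 7, a thin pair is therefore bridged with conditional probability at most $1/5$.

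Let $W$ count the present, thin, bridged pairs, and let $U$ count the present, thin, unbridged pairs. Summing over pairs gives $\mathbb EW\le\mathbb EU/4$.

List the black clusters that are links as $K_1,\dots,K_N$, in the cyclic order of their paths. A present pair is bridged unless it has the form $(K_i,K_{i+1})$. Hence $U\le N$.

If $N\ge3$, the $N$ pairs $(K_i,K_{i+2})$ are all bridged. Each edge lies in at most two of the graphs $G(K_i,K_{i+2})$, so at most $10A\mathcal C$ of these pairs fail to be thin. Thus $W\ge N-2-10A\mathcal C$, whatever the value of $N$. Taking expectations gives $\frac34\mathbb EN\le2+10A\mathcal C$. ∎

**Proposition 9.** There is an absolute constant $C_1$ such that
$$\mathbb P(x\not\leadsto y)\ge e^{-C_1(1+\mathcal C)}.$$

*Proof.* List the neighbours of $x$ in cyclic order. For a set $I$ of them, let $E_I$ be the event that some vertex of $I$ lies in a black cluster of $G-\{x,y\}$ adjacent to $y$. Put $\phi(I)=-\log\mathbb P(E_I^c)$. Harris's inequality makes $\phi$ subadditive, and $\phi\le\log2$ on singletons.

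Greedily split the list into consecutive intervals $I_1,\dots,I_k$ with $\log4\le\phi(I_j)\le\log8$, and a possibly empty remainder with $\phi<\log4$. By subadditivity,
$$-\log\mathbb P(x\not\leadsto y)\le(k+1)\log8. \tag{4}$$

Call $j\le k/2$ *good* if both $E_{I_{2j-1}}$ and the white version of $E_{I_{2j}}$ occur. Each of these events has probability at least $3/4$. So $j$ is good with probability at least $1/2$.

Two good indices give neighbours $b,w,b',w'$ of $x$ in this cyclic order, where $b,b'$ lie in black links and $w,w'$ lie in white links. There is a simple path from $w$ to $w'$ in $G-x$ that uses only white vertices and possibly $y$. Together with $x$, it forms a cycle separating $b$ from $b'$. So $b$ and $b'$ lie in different black clusters of $G-\{x,y\}$.

Hence $N$ is at least the number of good indices, and $\mathbb EN\ge(k-1)/4$. Combine this with Lemma 8 and (4). ∎

## 6. Exponential decay in the resistance

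Contracting a connected vertex set preserves planarity. After a contraction we discard self-loops and merge parallel edges, which can only decrease energies.

We may assume $G$ is connected. Put $R=\mathcal R(x,Y)$. Let $v$ be the voltage of the unit current: $v(x)=0$, $v=R$ on $Y$, and $v$ is harmonic elsewhere. We use three facts.

**(V1)** For $0\le t<R$, the set $\{v\le t\}$ is connected. For $0<t\le R$, every component of $\{v\ge t\}$ or of $\{v>t\}$ meets $Y$. Both statements follow from the maximum principle.

**(V2)** For almost every $s\in(0,R)$, the increments $|dv(e)|$ of the edges crossing level $s$ sum to 1. In particular $|dv(e)|\le1$ for every edge. For $0\le a<b\le R$, the truncation $v_{a,b}=\max(a,\min(v,b))$ satisfies
$$\mathcal E(v_{a,b})\le\sum_e|dv(e)|\,|dv_{a,b}(e)|=\int_a^b\sum_{e\text{ crosses }s}|dv(e)|\,ds=b-a.$$

**(V3)** Let $0<t<R$. For a component $U$ of $\{v>t\}$, let $I(U)>0$ be the sum of $|dv|$ over its boundary edges. Then $\sum_UI(U)=1$. By conservation of current, the computation in (V2) shows that $v_{t,R}$ has energy at most $I(U)(R-t)$ on the edges meeting $U$.

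**Lemma 10.** Suppose that $\mathcal R(x,Y)\ge L$ implies $\mathbb P(x\leadsto Y)\le q$ in all finite planar graphs. Then always
$$\mathbb P(x\leadsto Y)\le q^{\lfloor\mathcal R(x,Y)/L\rfloor}.$$
The same holds if hypothesis and conclusion are both restricted to singletons $Y$.

*Proof.* For $0\le j<\lfloor R/L\rfloor$, contract $\{v\le jL\}$ to a vertex $x_j$, and let $Y_j=\{v\ge(j+1)L\}$. If $Y$ is a singleton, $Y_j$ is connected and we contract it too.

By (V2), $\mathcal R(x_j,Y_j)\ge L$. The event $x_j\leadsto Y_j$ depends only on vertices with $jL<v<(j+1)L$. These events are therefore independent, and $x\leadsto Y$ implies all of them. ∎

**Proof of Theorem 2.** If $\mathcal R(x,y)\ge2$, then $x,y$ are nonadjacent, and Proposition 9 bounds $\mathbb P(x\leadsto y)$ away from 1. Lemma 10 gives absolute constants with
$$\mathbb P(x\leadsto y)\le C_2e^{-c_2\mathcal R(x,y)}. \tag{5}$$

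A general set $Y$ cannot be contracted without losing planarity, so one more step is needed. Choose $M\ge2$ such that $8C_2e^{-c_2R/2}\le M^2/(2R^2)$ for all $R>0$. We prove by induction on the number of vertices that
$$\mathbb P(x\leadsto Y)\le(M/R)^2. \tag{6}$$
We may assume $R>M$. Consider the components $U$ of $\{v>R/2\}$.

*Components with $I(U)\le1/8$.* The complement of $U$ is connected by (V1), and it contains $x$ and its neighbours. Contracting it to a vertex $x_U$ gives a smaller planar graph. By (V3), $\mathcal R(x_U,Y\cap U)\ge R/(2I(U))$ in that graph. By induction, the sum of $\mathbb P(x\leadsto Y\cap U)$ over these components is at most
$$\sum_{U:\,I(U)\le 1/8}\frac{4M^2I(U)^2}{R^2}\le\frac{M^2}{2R^2}.$$

*Components with $I(U)>1/8$.* There are at most eight of these. Contract one such $U$ to a vertex $y$. The test function $v_{0,R/2}$ shows that $\mathcal R(x,y)\ge R/2$. By (5), these components contribute at most $8C_2e^{-c_2R/2}\le M^2/(2R^2)$.

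This proves (6). Lemma 10 with $L=2M$ and $q=1/2$ now gives part (a).

Part (b) follows from Proposition 9 unless $\mathcal C$ is small. For small $\mathcal C$, part (a) gives $\mathbb P(x\leadsto y)\le\min(1/2,C\mathcal C)$, and we use $1-t\ge e^{-2t}$ on $[0,1/2]$. ∎

**Proof of Theorem 1(a).** Apply Theorem 2(a) in the ball of radius $n$ about $x$, with $Y$ the set of vertices at distance $n$. Recurrence means that $\mathcal R(x,Y)\to\infty$. ∎

**Proof of Corollary 4.** In both parts, the absence of a white bottom–top crossing implies a black left–right crossing.

(a) Take the long sides to be horizontal, and consider the vertices whose cells meet the rectangle. Those whose cells meet the bottom side form a connected set, which we contract to $x$. Do the same at the top to get $y$. A truncated linear function of the height has increments $O(1/n)$ on $O(Q\rho n^2)$ edges. So $\mathcal C(x,y)=O(Q\rho)$. Apply Theorem 2(b) to white paths.

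(b) The contact graph stays planar when we add $x$ and $y$ adjacent to the bottom and top squares respectively. Let $h(s)$ be the height of the centre of $s$. Neighbouring squares with side lengths $a,a'$ contribute at most $(a^2+a'^2)/2$ to the energy. The edges at $x$ and $y$ contribute at most $1/2$ in total. So $\mathcal C(x,y)\le(1+\bar\Delta)/2$, and Theorem 2(b) applies. ∎

## 7. Coexistence in every half-plane

Let $T$ be transient, with degrees at most $\Delta$, and packed with carrier $\mathbb D$. Identify each vertex $u$ with the centre of its disc, whose radius is $r(u)$. The faces are straight triangles tiling $\mathbb D$. Put $d(z)=1-|z|$, and write $B(z,s)$ for open Euclidean discs.

By the ring lemma [RS], adjacent radii have ratio at most $\kappa=\kappa(\Delta)$. The function $d$ is concave, and $d(u)\ge r(u)$ at vertices. So points $z,z'$ of a common triangle satisfy $|z-z'|\le2\kappa\,d(z)$. With $\lambda=2\kappa+1$, this gives
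$$d(z')\le\lambda d(z),\qquad|z'-\xi|\le\lambda|z-\xi|\quad(\xi\in\partial\mathbb D). \tag{7}$$

For $S\subset\mathbb D$, let $V(S)$ be the set of vertices of the triangles meeting $S$. It is connected when $S$ is connected.

Put $\Lambda=\lambda^4$. For $\xi\in\partial\mathbb D$ and $0<s<1/(\lambda\Lambda)$, define
$$\mathcal A(\xi,s)=B(\xi,\Lambda s)\setminus B(\xi,s),\qquad
\Gamma(\xi,s)=V\big(\{(1-t)\xi:\ s/(2\lambda)\le t\le\lambda\Lambda s\}\big).$$
Let $H(\xi,s)$ be the event that no path from $B(\xi,s)$ to the complement of $B(\xi,\Lambda s)$ has all its interior vertices white. This event is increasing in the black set and depends only on vertices in $\mathcal A(\xi,s)$.

**Lemma 11.** There is $\delta=\delta(\Delta)>0$ with $\mathbb P(H(\xi,s))\ge\delta$. On $H(\xi,s)$, some infinite connected black set is contained in $\mathcal A(\xi,s)$ and meets $\Gamma(\xi,s)$.

*Proof.* Contract $V(\mathbb D\cap B(\xi,s))$ to $x$, and $V(\mathbb D\setminus B(\xi,\Lambda s))$ to $y$. By (7), the first set lies in $B(\xi,\lambda s)$, the second avoids $B(\xi,\lambda^3s)$, and they are nonadjacent.

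The function $h(z)=\min\{1,(|z-\xi|/s-\lambda)^+\}$ is 0 on the first set and 1 on the second. If $h$ is nonconstant on an edge, the discs of both endpoints lie in $B(\xi,2\Lambda s)$. Summing over such edges and comparing areas,
$$\mathcal E(h)\le s^{-2}\sum_{uw}(r(u)+r(w))^2\le8\Delta\Lambda^2.$$
Apply Theorem 2(b), for white paths, to an increasing sequence of finite subgraphs of the contracted graph. This proves the first claim.

Now assume $H(\xi,s)$. Let $W$ consist of the vertices in $B(\xi,s)$ and all vertices reachable from them by stepping only onto white vertices. Then $W$ and its neighbours lie in $B(\xi,\Lambda s)$.

Let $W_0$ be the component of $W$ containing $V(\mathbb D\cap B(\xi,s/\lambda))$. Let $W_1$ be the component of $T-W_0$ containing $V(\mathbb D\setminus B(\xi,\lambda\Lambda s))$. Both sets are infinite, and both meet $\Gamma(\xi,s)$.

Every edge leaving $W_1$ ends in $W_0$. Its endpoint in $W_1$ is black and lies in $\mathcal A(\xi,s)$. Each triangle contains zero or two such edges, so their duals form cycles and bi-infinite paths. A cycle is impossible, since one of the infinite connected sets $W_0,W_1$ would lie inside it.

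The connected set $\Gamma(\xi,s)$ contains both ends of some edge leaving $W_1$. Follow the bi-infinite dual path through that edge. The endpoints in $W_1$ of the edges it crosses form the required set. ∎

**Proof of Theorem 3(a).** Fix $\xi$ and let $s=\Lambda^{-3n}$, $n\ge1$. Consider the event that $H(\xi,s)$ holds, together with the colour-reversed versions of $H(\xi,s/\Lambda)$ and $H(\xi,\Lambda s)$. These events are independent over $n$, and each has probability at least $\delta^3$. So infinitely many occur.

Each occurrence produces an infinite black cluster contained in $B(\xi,\Lambda^2s)\setminus B(\xi,s/\Lambda)$. Hence every neighbourhood of $\xi$ contains infinitely many infinite black clusters.

Apply this to both colours and to a countable dense set of points $\xi$. Every half-plane contains the intersection of $\mathbb D$ with a neighbourhood of one of these points. ∎

## 8. Proof of Theorem 3(b)

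Nonamenability and bounded degree give $\mathcal E(h)\ge c\sum_uh(u)^2$ for finitely supported $h$, by Cheeger's inequality [LP, Chapter 6]. In particular $T$ is transient, and we keep the notation of Section 7. Constants may now depend on $T$, but not on the vertex under consideration.

**Step 1: geometry.** We claim that
$$r(v)\ge c\,d(v)\quad\text{for all vertices }v. \tag{8}$$
Suppose $L=\log\frac{d(v)}{2r(v)}\ge1$, and consider the finitely supported function
$$h(u)=\min\Big\{1,\ \frac1L\log^+\frac{d(v)}{2|u-v|}\Big\}.$$
The edges at $v$ contribute $O(L^{-2})$ to its energy. On any other edge, let $u$ be the endpoint nearer to $v$. The increment is at most $(1+\kappa)r(u)/(L|u-v|)$, and it vanishes unless $|u-v|<d(v)/2$. Since $r(u)\le|u-v|$ and the discs have disjoint interiors,
$$\sum_{0<|u-v|<d(v)/2}\frac{r(u)^2}{|u-v|^2}\le\frac4\pi\int_{r(v)\le|z-v|\le d(v)}\frac{d^2z}{|z-v|^2}\le16L.$$
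Thus $\mathcal E(h)\le C/L$. As $h(v)=1$, this bounds $L$ and proves (8).

We use two consequences of (8).

**(G1)** For $a\ge1$, a disc of radius $at$ contains at most $Ca^2$ vertices with $d\ge t$.

**(G2)** Every vertex $u\ne0$ has a neighbour $u'$ with $d(u')\le(1-c)d(u)$.

For (G2), follow the outward radial ray from $u$. It meets an edge joining two neighbours of $u$. That edge is covered by their discs, so the meeting point is at distance at least $r(u)$ from $u$. By convexity, one endpoint has modulus at least $|u|+r(u)$.

**Step 2: local survival at $1/2$.** Put $K=2\lambda^2\Lambda$. From now on consider only vertices $v$ with $d(v)<1/K$. Define
$$B_v=B(v/|v|,\,Kd(v)),\qquad B_v^+=B(v/|v|,\,2Kd(v)).$$
The set $\Gamma(v/|v|,d(v))$ is connected, contains $v$, and lies in $B_v$. By (7) and (G1), it has bounded size. Requiring it to be black, and using Lemma 11 and Harris's inequality, we get a constant $\alpha>0$ with
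$$\mathbb P(v\text{ lies in an infinite connected black subset of }B_v)\ge\alpha. \tag{9}$$

**Step 3: a large frontier.** Let $t_j=d(v)\lambda^{-j}$, and let $S_j$ be the black cluster of $v$ in $B_v\cap\{d\ge t_j\}$. Let $F_j$ be the set of vertices in $B_v\cap\{d<t_j\}$ that are adjacent to $S_j$. It is determined by the colours in $B_v\cap\{d\ge t_j\}$. By (7), its vertices have $d\ge t_{j+1}$.

If $F_j$ is entirely white, all later $F_i$ are empty. So the events "$F_j$ is nonempty and entirely white" are disjoint. For every integer $m$ it follows that
$$\sum_j\mathbb P(0<|F_j|\le m)\le2^m.$$
By (9), $\mathbb P(F_j\ne\emptyset)\ge\alpha$ for all $j$. Hence, for any $j_0$, some $j=j(v)$ between $j_0$ and $j_0+\lceil2^{m+1}/\alpha\rceil$ satisfies $\mathbb P(|F_j|>m)\ge\alpha/2$.

By (G1), the number of vertices on which this event depends is bounded in terms of $m$ and $j_0$. So there is $p=p(m,j_0)\in(1/4,1/2)$ such that
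$$\mathbb P_p(|F_{j(v)}|>m)\ge\alpha/4\quad\text{for all }v. \tag{10}$$

**Step 4: independent continuations.** Write $t=t_j$ and let $w\in F_j$. By (G2), there is a path of bounded length from $w$ to a vertex $w'$, along which $d$ decreases, with $2Kd(w')<t$. For $p\ge1/4$ this path is black with probability at least a constant $\eta>0$.

The path and the vertices of $B^+_{w'}$ lie in $\{d<t\}\cap B(w,K't)$, for a constant $K'$. By (G1), any set of $m$ vertices of $F_j$ contains at least $c'm$ vertices $w$ whose discs $B(w,K't)$ are pairwise disjoint. The constants $\eta,K',c'$ do not depend on $m$ or $j_0$.

Choose $j_0$ with $K'\lambda^{-j_0}\le K$, so that these discs lie in $B_v^+$. Put $\beta=\alpha/8$, and choose $m$ with $(1-\eta\beta)^{c'm}\le1/2$. Take $p<1/2$ as in (10).

Fix $\varepsilon>0$. Let $J_v$ be the event that a black path in $B_v^+$ joins $v$ to $\{d\le\varepsilon\}$. We claim that $\mathbb P_p(J_v)\ge\beta$ for all $v$.

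If $d(v)\le\varepsilon$, the probability is $p\ge\beta$. Only finitely many vertices remain, and we treat them by induction in order of increasing $d$.

Reveal the colours in $B_v\cap\{d\ge t_{j(v)}\}$. If $|F_{j(v)}|>m$, select at least $c'm$ vertices $w$ as above. For each, consider the event that its path to $w'$ is black and $J_{w'}$ occurs. By induction and Harris's inequality, this has probability at least $\eta\beta$. These events depend on disjoint sets of unrevealed vertices, and each of them implies $J_v$. Therefore
$$\mathbb P_p(J_v)\ge\frac\alpha4\big(1-(1-\eta\beta)^{c'm}\big)\ge\beta.$$

Letting $\varepsilon\to0$ shows that $v$ lies in an infinite black cluster with $\mathbb P_p$-probability at least $\beta$. Hence $p_c(T)\le p<1/2$. ∎
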